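\documentclass[a4paper,11pt,twoside,fleqn]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\spt}{spt}

\begin{document}

\title{Geodesic nets as limits of solutions to the Ginzburg-Landau equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $L$ be a Hermitian line bundle over a closed oriented Riemannian manifold $M$. To a unitary connection $A$ and a section $\phi$ we associate the energy density
\[e_\eps = \eps^2 |F_A|^2 + |D_A\phi|^2 + \frac{1}{4\eps^2}(1-|\phi|^2)^2\]
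and the vorticity $J = iF_A + d\langle D_A\phi,i\phi\rangle$. The critical points of $\int_M e_\eps$ are the solutions of the self-dual Ginzburg-Landau equations
\begin{equation}\label{GL}
d^*F_A = \frac{1}{2\eps^2}\big(\phi\,\overline{D_A\phi}-\overline\phi\,D_A\phi\big),\qquad
D_A^*D_A\phi = \frac{1}{2\eps^2}(1-|\phi|^2)\,\phi .
\end{equation}

A.~Pigati and D.~Stern \cite{PS} proved that, as $\eps\to0$, solutions of bounded energy concentrate along a stationary integral varifold of codimension two. One would like to know which varifolds arise in this way. According to a theorem of S.~Brendle \cite{Br}, every nondegenerate minimal submanifold $S$ of codimension two does (here $S$ has to be oriented). A gluing construction with precise asymptotics was carried out by M.~Badran and M.~del Pino \cite{BP}, and G.~De Philippis and A.~Pigati \cite{DP} gave a variational proof. In all of these results, $S$ is smooth and embedded.

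Our purpose is to remove the smoothness assumption in dimension three, allowing $S$ to have any number of quadruple junctions. Such junctions do not disappear when the metric is perturbed. No symmetry is assumed, and $S$ may have arbitrary Morse index.

From now on, $\dim M=3$. A \emph{geodesic net} is a finite disjoint union $S$ of simple closed geodesics and embedded finite graphs with geodesic edges. We require that each vertex has valence at least three, and that the unit vectors pointing from a vertex into its edges add up to zero. All edges have multiplicity one. The second variation of length is
\[Q(X,X)=\int_S \Big(|\nabla_\tau X^\perp|^2-R(X^\perp,\tau,\tau,X^\perp)\Big).\]
Here $\tau$ is the unit tangent, and $X$ is a continuous vector field along $S$ which is of class $H^1$ on each edge. As in \cite{St}, we call $S$ \emph{nondegenerate} if every field in the null space of $Q$ is tangential along each edge.

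Suppose that all vertices have valence four. An orientation of the edges is \emph{admissible} if each vertex has two incoming and two outgoing edges, and no outgoing edge is the smooth continuation of an incoming one. By Euler's theorem, the first condition can always be met. The second is automatic except at a \emph{crossing}, that is, a vertex whose four directions have the form $\pm a,\pm b$. An admissible orientation turns $S$ into an integral cycle.

\begin{theorem}\label{main}
Let $M$ be a closed oriented Riemannian three-manifold. Let $S\subset M$ be a nondegenerate geodesic net whose vertices have valence four, with an admissible orientation. Let $L$ be the line bundle whose first Chern class is Poincar\'e dual to $[S]$. Then, for every sufficiently small $\eps>0$, the equations \eqref{GL} have a smooth solution on $L$ such that
\[\frac{1}{2\pi}\,e_\eps\,d\mathrm{vol}\to\mathcal{H}^1|_S,\qquad \frac1{2\pi}\,J\to S\qquad(\eps\to0)\]
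in the sense of measures and currents, respectively.
\end{theorem}

If $S$ has no vertices, this is the three-dimensional case of the results in \cite{Br,BP,DP}. In general, each admissible orientation produces its own family of solutions, so the same limit measure can occur on many line bundles. The theorem applies, for instance, to a figure-eight geodesic which is nondegenerate as a net, once we reverse the orientation of one of its loops. By pulling back to a product $M\times N$, we obtain solutions concentrating on $S\times N$ in any dimension.

Let us say that a geodesic net $S$ is a \emph{Ginzburg-Landau limit} if $\frac1{2\pi}e_\eps\,d\mathrm{vol}\to\mathcal H^1|_S$ for a sequence of solutions on some line bundle, with $\eps\to0$. For generic metrics, we can decide which nets of valence at most four have this property.

\begin{theorem}\label{generic}
For any metric, all vertices of a Ginzburg-Landau limit have even valence. For a residual set of smooth metrics on $M$, a geodesic net whose vertices have valence at most four is a Ginzburg-Landau limit if and only if it has no vertex of valence three.
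\end{theorem}

Three cases remain open: vertices of valence six or more, nets with crossings which have no admissible orientation, and general junctions in dimension at least four.

M.~Badran, M.~Guaraco and A.~Halavati \cite{BGH} showed that limits of stable solutions on three-manifolds are unions of closed immersed geodesics. The solutions in Theorem \ref{main} are therefore unstable for small $\eps$ as soon as one vertex is not a crossing, even if $Q\geq0$. For the equation without magnetic field, M.~Caselli and N.~Picenni \cite{CP} constructed an entire solution on $\R^3$ which vanishes on two perpendicular lines.

The proof uses the gradient flow and a degree argument. This scheme is taken from \cite{DP}, and goes back to R.~Jerrard and P.~Sternberg \cite{JS} and to A.~Colinet, R.~Jerrard and P.~Sternberg \cite{CJS}. The new point is the treatment of the vertices. The four edges at a vertex can be reconnected in two ways, both of which shorten $S$. We show that the vertex is a mountain pass between the two, in the weak topology of integral cycles. In this way we avoid any need for a model solution at the junction.

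In Section 2, we collect the facts about the gradient flow that we need. In Section 3, we study flow lines along which the energy is almost constant, and show that the limiting vorticity cannot vanish on an edge of multiplicity one.

In Section 4, we analyze the length functional on nets close to $S$. In Section 5, we introduce one nonlinear constraint for each vertex, and bound from below the mass of the cycles which satisfy these constraints. In Section 6, we show that $S$ is isolated among the limits found in Section 3.

In Section 7, we construct a family of test configurations which passes through all reconnections of $S$. Theorem \ref{main} is proved in Section 8, and Theorem \ref{generic} in Section 9.

\section{The gradient flow}

For a pair $U=(A,\phi)$ we write $D=D_A$ and
\[\omega=iF_A,\quad w=1-|\phi|^2,\quad j=\langle D\phi,i\phi\rangle,\quad \Psi(X,Y)=2\langle iD_X\phi,D_Y\phi\rangle.\]
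Then $dj=\Psi-|\phi|^2\omega$ and $|\Psi|\le|D\phi|^2$. Hence the closed two-form $J=\Psi+w\,\omega$ satisfies $|J|\le e_\eps$. We put
\[\mu(U)=\frac{e_\eps}{2\pi}\,d\mathrm{vol},\qquad \E(U)=\mu(U)(M),\qquad T(U)(\eta)=\frac1{2\pi}\int_M J\wedge\eta.\]
The mass of a one-current $T$ is denoted by $\M(T)$, and the weight measure of a current or varifold by $|\cdot|$. On sets of bounded mass, weak convergence of currents is convergence in the norm
\[\|T\|=\sup\{T(\eta):\|\eta\|_{C^1}\le1\}.\]

Write $A=A_0-i\alpha$ for a fixed connection $A_0$. By a \emph{flow line} we mean a smooth solution of
\begin{equation}\label{flow}
\dot\phi=-D^*D\phi+\frac{1}{2\eps^2}\,w\,\phi,\qquad \dot\alpha=-d^*\omega+\frac1{\eps^2}\,j
\end{equation}
which is defined for all $t\ge0$ and satisfies $|\phi|\le1$. By the maximum principle, solutions of \eqref{GL} are constant flow lines. Along a flow line,
\[\frac{d}{dt}\E=-\frac{1}{\pi}\,\D,\qquad \D=\int_M\big(|\dot\phi|^2+\eps^2|\dot\alpha|^2\big).\]
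The following results are due to D.~Parise, A.~Pigati and D.~Stern \cite{PPS1,PPS2}. They are stated in this form in \cite[Section 1.2]{DP}.

\begin{theorem}\label{pps}
(i) Let $\eps_k\to0$, and let $U_k$ be smooth pairs on $L$ with bounded energy. Along a subsequence, $\mu(U_k)\to\mu$ and $T(U_k)\to T$, where $T$ is an integral cycle and $|T|\le\mu$.

(ii) Every smooth pair with $|\phi|\le1$ is the initial value of a unique flow line, which depends continuously on the initial value.

(iii) Let $\eps_k\to0$, and let $U_k(t)$ be flow lines with bounded initial energy. Along a subsequence, $\mu(U_k(t))\to\mu_t$ for all $t\ge0$. The family $\mu_t$ is a Brakke flow, and $\mu_t$ is the weight of an integral one-varifold for almost every $t$.
\end{theorem}

We also use two classical groups of results. First, every finite energy solution on $\R^2$ satisfies $J=\pm e_\eps\,dy_1\wedge dy_2$ with a constant sign, and its energy is an integer multiple of $2\pi$. There is a radially symmetric solution of degree one and energy $2\pi$, whose energy density decays exponentially \cite{JT,Ta}.

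Second, stationary integral one-varifolds obey the monotonicity formula and Allard's compactness and regularity theorems \cite{Al,AA}. Their tangent cones are finite sums of rays, so the density takes values in $\{1,\frac32,2,\dots\}$ on the support. Near a point of density one, the varifold is a geodesic. If a sequence of such varifolds converges to a geodesic segment of multiplicity one, then in the interior they are eventually single geodesic segments, and these converge smoothly.

\begin{proposition}\label{basic}
Let $U(t)$ be a flow line with $\E(U(0))\le\Lambda$.

(i) There is a constant $C=C(M,\Lambda)$, independent of $\eps$, such that
\[\|T(U(t_1))-T(U(t_2))\|^2\le C\,|t_1-t_2|\,|\E(U(t_1))-\E(U(t_2))|.\]

(ii) Along a sequence of times tending to infinity, $U(t)$ converges in $H^1$, up to gauge transformations, to a smooth solution of \eqref{GL}.
\end{proposition}

\begin{proof}
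We have $\dot J=d\big(2\langle D\phi,i\dot\phi\rangle+w\,\dot\alpha\big)$. Hence $|\frac{d}{dt}T(U)(\eta)|\le C\,\|d\eta\|_{C^0}\,\D^{1/2}$, and (i) follows by integration.

For (ii), choose times at which $\D\to0$. At these times, choose a gauge in which $d^*\alpha=0$ and the harmonic part of $\alpha$ is bounded. Then $\alpha$ is bounded in $H^1$. Since $|j|\le|D\phi|$, the second equation in \eqref{flow} bounds $\alpha$ in $H^2\subset C^0$. The first equation then bounds $\phi$ in $H^2$. A subsequence converges in $H^1\cap C^0$ to a weak solution, which is smooth by elliptic regularity.
\end{proof}

\section{Flow lines with almost constant energy}

The last assertion of the next result will serve to rule out triple junctions. Its proof adapts the discrepancy estimate and the slicing argument of \cite{PS,PPS2}.

\begin{proposition}\label{slow}
Let $\eps_k\to0$, and let $U_k(t)$ be flow lines such that $\E(U_k(0))$ and $\E(U_k(2))$ converge to the same finite number $\Lambda$. After passing to a subsequence, there are a time $t_*\in(1,2)$, a stationary integral one-varifold $V$ of mass $\Lambda$, and an integral cycle $T$ with $|T|\le|V|$, such that
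\[\mu(U_k(t_*))\to|V|,\qquad T(U_k(t))\to T\quad\text{for all }t\in[0,2].\]
Near every point at which $V$ has density one, $T$ has multiplicity $\pm1$.
\end{proposition}

\begin{proof}
The Brakke flow given by Theorem \ref{pps} has constant mass on $[0,2]$. By Brakke's inequality, it is stationary at almost every time in this interval. Since $\D\to0$ in $L^1(0,2)$, we may assume that $\D\to0$ almost everywhere. Choose $t_*\in(1,2)$ such that $\D(t_*)\to0$ and $\mu_{t_*}=|V|$ for a stationary integral varifold $V$. Theorem \ref{pps}(i) and Proposition \ref{basic}(i) provide $T$. It remains to prove the last assertion. We omit the index $k$ and write $e=e_\eps$.

\emph{Step 1.} The flow equations give
\begin{align}
(\partial_t-\Delta)\,w&=2|D\phi|^2-\eps^{-2}|\phi|^2w,\label{weq}\\
(\partial_t+dd^*+d^*d)\,\omega&=\eps^{-2}(\Psi-|\phi|^2\omega).\notag
\end{align}
By the Weitzenb\"ock formula and Kato's inequality, the function $\beta=\eps|\omega|-\frac{w}{2\eps}$ satisfies
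\[(\partial_t-\Delta)\,\beta\le-\eps^{-2}|\phi|^2\beta+C\eps|\omega|\]
in the weak sense. Thus $(\partial_t-\Delta)\beta_+\le C\eps|\omega|$. Both $\beta_+$ and $\eps|\omega|$ are bounded in $L^2$. For $t\le2$, the heat semigroup maps $L^2$ to $L^\infty$ with norm at most $Ct^{-3/4}$. Duhamel's formula therefore yields $\beta\le C$ at time $t_*$.

From now on, we work at that time. We have $\int e^{1/2}\to0$, because the energy concentrates on a compact set of volume zero. Consequently,
\begin{equation}\label{disc}
\eps^2|\omega|\le\frac w2+C\eps,\qquad \int_M\Big(\eps^2|\omega|^2-\frac{w^2}{4\eps^2}\Big)_+\le C\int_M\eps|\omega|\to0.
\end{equation}

\emph{Step 2.} Fix a smooth function $\varphi\ge0$. We multiply \eqref{weq} by $\varphi w$, and the second equation in \eqref{flow} by $\eps^2\varphi j$. Using $\|w\|_{L^2}\le C\eps$, $\D\to0$ and \eqref{disc}, we obtain
\begin{align*}
\int\varphi\,\big(|dw|^2+\eps^{-2}|\phi|^2w^2\big)&=2\int\varphi\,w\,|D\phi|^2+o(1),\\
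\int\varphi\,\big(|j|^2+\eps^2|\phi|^2|\omega|^2\big)&=\eps^2\int\varphi\,\langle\omega,\Psi\rangle+o(1)\le\frac12\int\varphi\,w\,|D\phi|^2+o(1).
\end{align*}
Since $|\phi|^2|D\phi|^2=|j|^2+\frac14|dw|^2$, it follows that $\int\varphi\,|\phi|^2e\le\int\varphi\,we+o(1)$. Hence $\int\varphi\,e\le2\int\varphi\,we+o(1)$, and so
\begin{equation}\label{core}
\int_{\{w\ge1/4\}}\varphi\,e\ge\frac14\int\varphi\,e-o(1).
\end{equation}

\emph{Step 3.} Near a point of density one, $V$ is a geodesic. Let $(y,z)\in\R^2\times\R$ be Fermi coordinates along it, and let $N=\{|y|<\rho,\ |z|<\rho\}$ be a small cylinder. In $N$, the cycle $T$ is an integer multiple $\nu$ of the axis. Let $\chi(y)$ be a cut-off function which equals $1$ near $y=0$. Then $\int_N(|y|+|d\chi|)\,e\to0$.

The stress-energy tensor
\[\Theta(X,Y)=e\,\langle X,Y\rangle-2\langle D_X\phi,D_Y\phi\rangle-2\eps^2\langle\iota_X\omega,\iota_Y\omega\rangle\]
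satisfies
\begin{equation}\label{stress}
\Big|\int_M\langle\Theta,\nabla X\rangle\Big|\le C\,\D^{1/2}\,\|X\|_{C^0}.
\end{equation}
Indeed, the integral is, up to sign, the first variation of the energy in the direction $(\iota_X\omega,D_X\phi)$. Put $e^\top=|D_{\partial_z}\phi|^2+\eps^2|\iota_{\partial_z}\omega|^2$. Up to errors bounded by $C|y|e$, we have
\[\Theta_{11}+\Theta_{22}=2e^\top+2\Big(\frac{w^2}{4\eps^2}-\eps^2|\omega|^2\Big),\qquad \Theta_{zz}=e-2e^\top.\]
Take $X=\chi(y)\zeta(z)(y_1\partial_1+y_2\partial_2)$ in \eqref{stress}, where $\zeta\ge0$ is a cut-off function. In view of \eqref{disc}, we obtain $\int_Ne^\top\to0$ after shrinking $N$.

Let $dm=\sqrt{\det g}\,dy$, and consider the following integrals over the slices of $N$:
\begin{align*}
h(z)&=\int\chi\,e\,dm, & a(z)&=\int\chi\,\Theta(\nabla z,\partial_z)\,dm,\\
b(z)&=\int(e^\top+|y|e)\,dm, & q(z)&=\int\chi\,J.
\end{align*}
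Then $|h-a|\le Cb$ and $\|b\|_{L^1}\to0$. Since $|\nabla\partial_z|\le C|y|$, the choice $X=\chi(y)\zeta(z)\partial_z$ in \eqref{stress} shows that $\|a'\|_{L^1}\to0$. Since $dJ=0$, we also have $\|q'\|_{L^1}\to0$. The weak limits of $a$ and $q$ are $2\pi$ and $2\pi\nu$. Therefore $a\to2\pi$ and $q\to2\pi\nu$ uniformly.

\emph{Step 4.} Let $G$ be the set on which the Hardy-Littlewood maximal function of $b$ is at most $\|b\|_{L^1}^{1/2}$. The measure of its complement tends to zero. Since $h\le a+Cb$, so does the integral of $h$ over the complement. By \eqref{core}, we can find points $(y_k,z_k)$ such that $w(y_k,z_k)\ge\frac14$, $y_k\to0$, $z_k\in G$ and $|z_k|\le\rho/2$.

We dilate by the factor $\eps_k^{-1}$ about these points. Fix $R>0$. In the dilated slab $\{|z|<R\}$, the integral of $\chi e$ is at most $4\pi R+o(1)$, and the integral of $e^\top$ tends to zero. The dilated pairs solve \eqref{GL} with $\eps=1$, up to an error which tends to zero in $L^2$. As in Proposition \ref{basic}(ii), they are bounded in $H^2$ in local Coulomb gauges. Thus a subsequence converges, locally in $H^1\cap C^0$, to a solution on $\R^3$ with $e^\top=0$.

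In a suitable gauge, the limit is independent of $z$. It defines a solution on $\R^2$ with energy at most $2\pi$ and $w(0)\ge\frac14$. Its energy is therefore exactly $2\pi$, and $\int_{\R^2}J=\pm2\pi$. So the limit accounts for all of the energy in the slab. Since $|J|\le e$, the mean value of $q$ over $(z_k-\eps_k,z_k+\eps_k)$ converges to $\pm2\pi$. This gives $\nu=\pm1$.
\end{proof}

\section{The length functional near $S$}

In Sections 4--8, the net $S$ is as in Theorem \ref{main}. We denote its length by $\ell$ and the number of its vertices by $m$.

On each closed geodesic in $S$, we mark a point $o$ and a small geodesic disc through $o$ orthogonal to $S$. We treat this component as an edge with both ends at $o$. Let $\mathcal X$ be the Hilbert manifold of all $H^1$ maps $f:S\to M$ which send each marked point into its disc, and let $\iota\in\mathcal X$ be the inclusion. The functional
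\[\F(f)=\sum_{\text{edges }I}\Big(|I|\int_I|f'|^2\Big)^{1/2}\]
is smooth near $\iota$. If $f$ has constant speed on each edge, then $\F(f)=\length(f)$. A geodesic net parametrized in this way is a critical point of $\F$.

We will use the following observation twice. Suppose that $f_k$ has constant speed on each edge, that $f_k\to\iota$ uniformly after a monotone reparametrization of the edges, and that $\limsup\length(f_k)\le\ell$. Then the length of each edge converges. It follows that $f_k\to\iota$ weakly in $H^1$ with convergence of the Dirichlet integrals, hence strongly in $H^1$.

The penalization in part (ii) below follows B.~White \cite{Wh} and \cite{DP}.

\begin{proposition}\label{hessian}
There are an integer $q\ge0$, smooth vector fields $X_1,\dots,X_q$ on $M$, and smooth one-forms $\eta_1,\dots,\eta_q$ vanishing near the vertices, with the following properties. Let $P_0(T)=(T(\eta_1),\dots,T(\eta_q))$, and let $\Phi_\xi$ be the time-one flow of $\sum\xi_iX_i$.

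(i) The Hessian of $\F$ at $\iota$ is invertible. In particular, $\iota$ is an isolated critical point.

(ii) $\F(f)+|P_0(f_\#S)|^2\ge\ell$ for all $f$ near $\iota$ in $\mathcal X$.

(iii) $\length(\Phi_\xi S)\le\ell-\frac14|\xi|^2$ and $\langle P_0(\Phi_\xi S),\xi\rangle\ge\frac12|\xi|^2$ for all small $\xi\in\R^q$.
\end{proposition}

\begin{proof}
Put $a=\langle X,\tau\rangle$, and let $\overline{a'}$ be the mean value of $a'$ on an edge. The Hessian of $\F$ at $\iota$ is
\[H(X,X)=Q(X,X)+\sum_I\int_I(a'-\overline{a'})^2.\]
It differs from the square of the $H^1$ norm by a compact form. Let $\mathcal T\subset T_\iota\mathcal X$ be the subspace of tangential fields. These fields vanish at the vertices and at the marked points. Hence $H$ is positive definite on $\mathcal T$, and its $H$-orthogonal complement $\mathcal T^\perp$ consists of the fields for which $a'$ is constant on each edge. A null vector of $H$ lies in $\mathcal T^\perp$, and is therefore a null vector of $Q$. Since $S$ is nondegenerate, it also lies in $\mathcal T$, so it vanishes. This proves (i).

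Choose a basis $X_1,\dots,X_q$ of a maximal negative subspace of $\mathcal T^\perp$ with $H(X_i,X_l)=Q(X_i,X_l)=-\delta_{il}$, and put $\lambda_i=-H(X_i,\cdot)$. Then $H+2\sum\lambda_i^2$ is coercive, $\lambda_i(X_l)=\delta_{il}$, and $\lambda_i$ vanishes on $\mathcal T$.

Consider the functionals $X\mapsto\int_S\langle X,Y\rangle$, where $Y$ is a smooth normal field with compact support in the interior of the edges. Their common kernel is $\mathcal T$, so they are dense in the annihilator of $\mathcal T$. Each of them is the differential at $\iota$ of $f\mapsto f_\#S(\eta)$, where $\eta=\chi(y)\langle y,Y(z)\rangle\,dz$ in Fermi coordinates. Note that $S(\eta)=0$. We approximate each $\lambda_i$ by such a functional, and call the corresponding form $\eta_i$. We also approximate each $X_i$ in $H^1$ by the restriction of a smooth vector field on $M$; for this, one first makes $X_i$ constant in coordinates near each vertex. If the approximations are close enough, (ii) and (iii) follow from Taylor's formula.
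\end{proof}

\section{Cycles close to $S$}

Fix $\rho>0$ so small that the balls $B_{4\rho}(v)$ about the vertices are disjoint convex normal neighborhoods. We also require that each of them meets $S$ in four radial segments, and that the forms $\eta_i$ vanish on them.

At a vertex $v$, let $a_1,a_2$ be the directions of the incoming edges and $b_+,b_-$ those of the outgoing edges, all pointing away from $v$. The \emph{pairing with sign $\pm$} joins $a_1$ to $b_\pm$ and $a_2$ to $b_\mp$. For each direction $a$, let $W(a)$ be a thin compact neighborhood of the segment $\{\exp_v(ta):\rho/2\le t\le\rho\}$. These four sets are chosen to be disjoint, and $W(a)$ does not meet the other three radial segments.

Let $\mathcal Z_\delta$ be the compact set of integral one-cycles $T$ with $\M(T)\le\ell$ and $\|T-S\|\le\delta$. Every integral one-cycle is a countable sum of closed Lipschitz curves whose lengths add up to its mass \cite[4.2.25]{Fe}.

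Given $\theta>0$, we say that $T\in\mathcal Z_\delta$ belongs to $K_\pm(v,\theta)$ if there is a function $u:M\to[0,1]$ with Lipschitz constant at most $1/\theta$ such that
\begin{gather*}
u=1\ \text{ on } W(a_1)\cup W(b_\pm),\qquad u=0\ \text{ on } W(a_2)\cup W(b_\mp),\\
T(u\,d\zeta)=0\quad\text{for all }\zeta\in C_c^\infty(B_\rho(v)).
\end{gather*}
Since $T$ is a cycle, the last condition means that the derivative of $u$ along $T$ vanishes $|T|$-almost everywhere in $B_\rho(v)$. Informally, $T$ is reconnected at $v$ according to the pairing with sign $\pm$, and the two strands are separated by a gap of total width $\theta$. By the Arzel\`a-Ascoli theorem and the mass bound, the sets $K_\pm(v,\theta)$ are closed.

\begin{proposition}\label{loops}
Let $T_k\to S$ be integral cycles with $\M(T_k)\le\ell$. Then $|T_k|\to|S|$. Along a subsequence, we can write $T_k=c_{k,1}+\dots+c_{k,N}+R_k$, with additive masses, such that the following holds. The $c_{k,i}$ are closed Lipschitz curves which converge uniformly to closed curves $c_i$. The curves $c_i$ run along $S$ at constant speed in the direction of its orientation, and together they cover each edge once. The cycle $R_k$ is a sum of closed curves of total length $\M(R_k)\to0$.
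\end{proposition}

\begin{proof}
The first assertion follows from the lower semicontinuity of mass. Decompose $T_k$ into closed curves $c_{k,i}$ of decreasing lengths $l_{k,i}\le\ell/i$, parametrized at constant speed. Along a subsequence, $c_{k,i}\to c_i$ uniformly and $l_{k,i}\to l_i$ for every $i$. A short closed curve $c$ bounds a disc of area at most $C\length(c)^2$, so
\begin{equation}\label{iso}
\|c\|\le C\length(c)^2.
\end{equation}
Hence the sums $\sum_i c_{k,i}$ converge uniformly in $k$, and $S=\sum_i c_i$. This gives
\[\ell\le\sum_i\length(c_i)\le\sum_i l_i\le\ell.\]
Equality forces $c_i$ to have constant speed $l_i$, and excludes any cancellation in the sum $\sum c_i$. So each nonconstant $c_i$ lies in $S$ and follows its orientation, and each edge is covered once. Only finitely many $c_i$ are nonconstant, and their lengths add up to $\ell$. The remaining curves form $R_k$.
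\end{proof}

\begin{proposition}\label{wall}
There is $\delta_0>0$ such that the following holds in $\mathcal Z_{\delta_0}$ for every $\theta>0$.

(i) The sets $K_+(v,\theta)$ and $K_-(v,\theta)$ are disjoint for each vertex $v$.

(ii) If $P_0(T)=0$ and $T$ lies in none of the sets $K_\pm(v,\theta)$, then $\M(T)\ge\ell-2m\theta$.
\end{proposition}

\begin{proof}
If (i) fails for every $\delta_0$, there are a vertex $v$ and cycles $T_k\to S$ which admit functions $u_k^+$ and $u_k^-$ for both signs at $v$. The product $u_k^+u_k^-$ has zero derivative along $T_k$ in $B_\rho(v)$. It equals $1$ on $W(a_1)$ and $0$ on the other three sets $W$. Let $u$ be a fixed smooth function with the same values on these sets. Choose $\zeta\in C_c^\infty(B_\rho(v))$ with $\zeta=1$ on $B_{\rho/2}(v)$. The mass of $T_k$ in the part of $\spt d\zeta$ outside the four sets $W$ tends to zero. Therefore,
\[0=T_k(u_k^+u_k^-\,d\zeta)=T_k(u\,d\zeta)+o(1)\to S(u\,d\zeta)=1,\]
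which is absurd.

If (ii) fails for every $\delta_0$, there are $\theta_k>0$ and $T_k\to S$ such that $P_0(T_k)=0$, $\M(T_k)<\ell-2m\theta_k$, and $T_k$ lies in none of the sets $K_\pm(v,\theta_k)$. We decompose $T_k$ as in Proposition \ref{loops}.

Fix a vertex $v$. The curves $c_i$ pass through $\overline B_{2\rho}(v)$ twice, along arcs $\gamma$ and $\gamma'$ which realize one of the two pairings. Say that $\gamma$ contains the directions $a_1,b_+$ and $\gamma'$ the directions $a_2,b_-$; the other case is symmetric. Let $\gamma_k,\gamma_k'$ be the arcs of the curves $c_{k,i}$ over the same parameter intervals. For large $k$, the remaining parts of these curves avoid $B_\rho(v)$. Put $d_k=\dist(\gamma_k,\gamma_k')$, so that $d_k\to0$. Let $l_k(v)$ be the total length of those curves in $R_k$ which meet $B_\rho(v)$. We claim that
\begin{equation}\label{gap}
d_k<\theta_k+\tfrac12\,l_k(v)
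\end{equation}
for large $k$.

To see this, let $\psi$ be the distance function from $\gamma_k'\cup W(a_2)\cup W(b_-)$. For large $k$, we have $\psi\ge d_k$ on $\gamma_k\cup W(a_1)\cup W(b_+)$. The function $\psi$ maps a closed curve onto an interval of at most half its length. Hence the curves of $R_k$ which meet $B_\rho(v)$ are mapped onto a set $Z\subset\R$ of measure at most $\frac12l_k(v)$. Define
\[u=\min\big\{1,\ \theta_k^{-1}\,\mathcal L^1([0,\psi]\setminus Z)\big\}.\]
This function has Lipschitz constant at most $1/\theta_k$, and is constant on each of these curves. It vanishes where $\psi=0$. If \eqref{gap} were false, it would equal $1$ where $\psi\ge d_k$, and $T_k$ would belong to $K_+(v,\theta_k)$. The claim follows.

We now restore the vertex. Let $x_k\in\gamma_k$ and $x_k'\in\gamma_k'$ be points at distance $d_k$. Both converge to $v$. Let $p_k,p_k'$ be the endpoints of $\gamma_k'$, and replace $\gamma_k'$ by the broken geodesic from $p_k$ through $x_k$ to $p_k'$. With $\varphi_k=\dist(p_k,\cdot)+\dist(p_k',\cdot)$, the new arc has length $\varphi_k(x_k)$, while the old one has length at least $\varphi_k(x_k')$. Near $v$, the functions $\varphi_k$ converge in $C^1$ to a function whose gradient at $v$ is $-(a_2+b_-)$. Distinct edges have distinct directions, so $|a_2+b_-|<2\kappa$ for a constant $\kappa<1$ depending only on $S$. Thus the length increases by at most $2\kappa\,d_k$.

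After doing this at every vertex, the modified curves define a map $f_k\in\mathcal X$, which we parametrize at constant speed on each edge. For large $k$, no curve of $R_k$ meets two of the balls $B_\rho(v)$. By \eqref{gap}, we obtain
\[\length(f_k)\le\M(T_k)-(1-\kappa)\,\M(R_k)+2m\theta_k<\ell-(1-\kappa)\,\M(R_k).\]
The observation in Section 4 shows that $f_k\to\iota$ in $H^1$. The modifications take place where the forms $\eta_i$ vanish. Hence, by \eqref{iso},
\[|P_0(f_{k\#}S)|=|P_0(R_k)|\le C\,\M(R_k)^2.\]
Proposition \ref{hessian}(ii) now gives
\[\ell\le\length(f_k)+C\,\M(R_k)^4<\ell-(1-\kappa)\,\M(R_k)+C\,\M(R_k)^4.\]
This is impossible for large $k$, since $\M(R_k)\to0$.
\end{proof}

\section{Stationary varifolds close to $S$}

\begin{proposition}\label{isolated}
There is $\delta_1>0$ with the following property. Let $V$ be a stationary integral one-varifold of mass $\ell$. Let $T$ be an integral cycle with $|T|\le|V|$ which has multiplicity $\pm1$ near every point where $V$ has density one. If $\|T-S\|\le\delta_1$, then $T=S$.
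\end{proposition}

\begin{proof}
We first note that $V$ has no point of density $\frac32$. A tangent cone at such a point consists of three distinct rays of multiplicity one. By Allard's theorem, $V$ then consists of three geodesic arcs of multiplicity one in a suitable small annulus. The cycle $T$ has multiplicity $\pm1$ on each of them, which contradicts $\partial T=0$.

Now let $(V_k,T_k)$ be a sequence of such pairs with $T_k\to S$. We have to show that $T_k=S$ for large $k$. Every limit of the measures $|V_k|$ dominates $|S|$ and has mass $\ell$. So $V_k$ converges to $S$ with multiplicity one. Away from the vertices, $V_k$ consists of single geodesic arcs which converge smoothly to the edges, and $T_k$ has multiplicity one on these arcs.

Fix a vertex $v$, and let $\Sigma_k$ be the set of points in $B_\rho(v)$ at which $V_k$ has density at least two. This set is compact and shrinks to $v$. Outside $\Sigma_k$, the support of $V_k$ in $B_\rho(v)$ is a union of disjoint geodesics. Four of these enter the ball through its boundary.

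Each of the four geodesics runs into $\Sigma_k$ when $k$ is large. Otherwise, one of them would pass through the ball, close to a diameter. The multiplicity of $T_k$ is constant along it. In the limit, an outgoing edge of $S$ would then be the smooth continuation of an incoming one, which is not admissible.

Next, we show that $\Sigma_k$ is a single point. If not, let $r_k>0$ be its diameter, and dilate by $r_k^{-1}$ about one of two points of $\Sigma_k$ at distance $r_k$. A subsequence converges to a stationary integral varifold $V_\infty$ in $\R^3$. Since $S$ has density two at $v$, the monotonicity formula shows that the density of $V_\infty$ at infinity is at most two. On the other hand, $V_\infty$ has two distinct points of density at least two. By the case of equality in the monotonicity formula, it is a cone about each of them, and so it is supported in a line. But the four geodesics converge to rays in the support of $V_\infty$ with four distinct directions. This is a contradiction.

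The ball $B_\rho(v)$ contains no closed geodesic and no geodesic loop. Hence $V_k$ consists in this ball of exactly four geodesics issuing from one point. It follows that $V_k$ is a geodesic net with a constant speed parametrization $f_k\in\mathcal X$, and that $f_k\to\iota$ in $H^1$. By Proposition \ref{hessian}(i), $f_k=\iota$ for large $k$. Then $T_k$ is supported in $S$ and has multiplicity one on each edge, so $T_k=S$.
\end{proof}

\section{Construction of the test family}

We work in normal coordinates at a vertex $v$. Let $C_0\subset\R^3$ be the oriented cone formed by the four rays. The vector $n=a_1+b_\pm=-(a_2+b_\mp)$ is nonzero because the orientation is admissible. The planar sectors spanned by $a_1,b_\pm$ and by $a_2,b_\mp$ lie on opposite sides of the plane $n^\perp$. We round off the corner of each sector, inside the sector and inside the unit ball. This produces a smooth embedded oriented one-manifold $C_\pm$, which agrees with $C_0$ outside the unit ball and is strictly shorter than $C_0$ inside. Put $C_s=|s|\,C_\pm$ for $\pm s>0$.

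For small $r>0$, let
\[\Omega=\{p=(\xi,s)\in\R^q\times\R^m:\ |\xi|\le r,\ |s_v|\le r\text{ for all }v\}.\]
Let $S_s$ be obtained from $S$ by replacing $C_0$ with $C_{s_v}$ near each vertex $v$, and let $S_p=\Phi_\xi(S_s)$. On $B_r(v)$, the metric $\Phi_\xi^*g$ differs from the Euclidean metric by $O(r)$. Proposition \ref{hessian}(iii) therefore implies that, for small $r$,
\begin{equation}\label{family}
\M(S_p)\le\ell-\frac14|\xi|^2-c\sum_v|s_v|,\qquad\langle P_0(S_p),\xi\rangle\ge\frac12|\xi|^2,
\end{equation}
where $c>0$.

\begin{proposition}\label{test}
Let $r$ be sufficiently small, and let $\gamma>0$. For every sufficiently small $\eps$, there is a smooth family of pairs $U_p$ on $L$, $p\in\Omega$, such that $|\phi|\le1$ and
\[\E(U_p)\le\M(S_p)+\gamma,\qquad\|T(U_p)-S_p\|\le\gamma.\]
\end{proposition}

\begin{proof}
\emph{Step 1.} We first write $S_p$ as the zero set of a complex function. For each vertex, the set $Z=\{(s,x):x\in C_s\}$ is a cone in $\R^4$. Away from the origin, it is a smooth cooriented surface on which the function $s$ has no critical points. Its intersection with $S^3$ is a cooriented link. Since $H^2(S^3;\mathbb Z)=0$, this link is the regular zero set of a smooth map $S^3\to\C$ which induces the given coorientation. Let $f_v:\R^4\to\C$ be the extension of this map which is homogeneous of degree one. Then $f_v(s,\cdot)$ vanishes exactly on $C_s$, and does so transversally except at $(s,x)=(0,0)$.

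Extend the functions $f_v(0,\cdot)$ along the edges to a function $\sigma_0$ on a neighborhood $\mathcal U$ of $S$. We require that $\sigma_0$ has zero set $S$, vanishes transversally along the edges, and induces their orientation. We may assume that the fields $X_i$ have compact support in $\mathcal U$. Let $\zeta_v$ be a cut-off function which equals $1$ near $v$ and is supported where $\sigma_0=f_v(0,\cdot)$. Define
\[\sigma_p=\Big(\sigma_0+\sum_v\zeta_v\,\big(f_v(s_v,\cdot)-f_v(0,\cdot)\big)\Big)\circ\Phi_\xi^{-1}.\]
On the support of $d\zeta_v$, the difference $f_v(s_v,\cdot)-f_v(0,\cdot)$ vanishes along $S$ and is $O(r)$ in $C^1$. So, for small $r$, the zero set of $\sigma_p$ is $S_p$. Moreover, $\sigma_p(x)$ is smooth in $(p,x)$ except where $s_v=0$ and $x=\Phi_\xi(v)$. By homogeneity, there is $c\in(0,1)$ such that
\[|d\sigma_p|\le c^{-1},\qquad|\sigma_p|\ge c\,\dist(\cdot,S_p),\]
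and such that both singular values of $d\sigma_p$ are at least $c$ along the smooth part of $S_p$. Here and below, $|d\sigma_p|$ is the operator norm.

We realize $L$ by gluing the trivial bundles over $\mathcal U$ and $M\setminus S$ with the transition function $\sigma_0/|\sigma_0|$. Its first Chern class is dual to $[S_p]=[S]$.

\emph{Step 2.} Fix a small number $t>0$. Let $\chi(p,x)$ be a cut-off function which vanishes on the balls $B_t(\Phi_\xi(v))$ and equals $1$ on the part of $S_p$ outside the balls $B_{2t}(\Phi_\xi(v))$. We choose its support so close to $S_p$ that $d\sigma_p$ has rank two there. Regarding $\sigma_p$ as a map to $\R^2$, put
\[\tilde\sigma_p=\big(\chi\,(d\sigma_p\,d\sigma_p^T)^{-1/2}+(1-\chi)\,\mathrm{I}\big)\,\sigma_p.\]
The matrix in parentheses is positive definite, so the zero set and its orientation are unchanged. Along $S_p$, the singular values of $d\tilde\sigma_p$ lie in $[c,c^{-1}]$. They are equal to $1$ outside the balls of radius $2t$.

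\emph{Step 3.} Let $\gamma'>0$. By cutting off the radial vortex near the origin and near infinity, we obtain a smooth pair $(B,\psi)$ on $\R^2$ with $|\psi|\le1$ and $\int e_1(B,\psi)\le2\pi(1+\gamma')$. Near the origin, $B$ is the trivial connection and $\psi=0$. Outside a disc of radius $R$, we have $\psi=y/|y|$ and $D_B\psi=0$. In particular, $\int J(B,\psi)=2\pi$. On $\mathcal U$, we define
\[U_p=(\tilde\sigma_p/\eps)^*(B,\psi).\]
Where $|\tilde\sigma_p|\ge R\eps$, the section is parallel and has unit length. Near $\partial\,\mathcal U$ it equals $\sigma_0/|\sigma_0|$. So $U_p$ extends to a pair on $L$ which has no energy outside $\mathcal U$. The family is smooth in $(p,x)$, because $(B,\psi)$ is trivial near the origin. It satisfies
\begin{gather*}
e_\eps(U_p)\le\max\{1,|d\tilde\sigma_p|^4\}\ \eps^{-2}\,e_1(B,\psi)(\tilde\sigma_p/\eps),\\
J(U_p)=(\tilde\sigma_p/\eps)^*J(B,\psi).
\end{gather*}

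Let $C'$ denote constants which may depend on $\gamma'$, but not on $t$, $p$ or $\eps$. In $B_t(\Phi_\xi(v))$, the energy density is at most $C'\eps^{-2}$ and is supported within distance $R\eps/c$ of $S_p$. This region has volume at most $C'\eps^2(t+\eps)$. Hence the balls of radius $t$ contribute at most $C'(t+\eps)$ to the energy, and thus also to the mass of $T(U_p)$.

Outside these balls, the level sets $\tilde\sigma_p^{-1}(y)$ with $|y|\le R\eps$ converge smoothly to $S_p$ as $\eps\to0$, uniformly in $p$. The part of $S_p$ in the balls of radius $2t$ has length at most $Ct$. The coarea formula now gives
\[\E(U_p)\le(1+\gamma')\,\M(S_p)+C't+o(1),\qquad\|T(U_p)-S_p\|\le C't+o(1),\]
uniformly in $p$. To finish, we choose first $\gamma'$, then $t$, and finally $\eps$ sufficiently small.
\end{proof}

\section{Existence of solutions}

We first show that a flow line cannot move away from $S$ without losing a definite amount of energy.

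\begin{proposition}\label{trap}
Let $0<2\delta\le\delta_1$. There is $\eta>0$ such that the following holds for all sufficiently small $\eps$. If a flow line satisfies $\|T(U(0))-S\|\le\delta$, and if $|\E(U(t))-\ell|\le\eta$ on an interval $[0,t_0]$, then $\|T(U(t))-S\|<2\delta$ on $[0,t_0]$.
\end{proposition}

\begin{proof}
Otherwise, there are $\eps_k\to0$, $\eta_k\to0$, flow lines $U_k$ and times $t_k$ such that
\[\|T(U_k(0))-S\|\le\delta,\qquad\|T(U_k(t_k))-S\|=2\delta,\]
and $|\E(U_k(t))-\ell|\le\eta_k$ on $[0,t_k]$. By Proposition \ref{basic}(i), we have $\delta^2\le C\,t_k\,\eta_k$, so $t_k\to\infty$. Proposition \ref{slow}, applied on the intervals $[t_k-2,t_k]$, yields a pair $(V,T)$ as in Proposition \ref{isolated} with $\|T-S\|=2\delta$. This contradicts that proposition.
\end{proof}

\begin{proposition}\label{exist}
Let $0<2\delta\le\min\{\delta_0,\delta_1\}$. For every sufficiently small $\eps$, there is a solution $U$ of \eqref{GL} on $L$ with $\|T(U)-S\|\le2\delta$ and $\E(U)\le\ell+\delta$.
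\end{proposition}

\begin{proof}
Let $\eta\le\delta$ be given by Proposition \ref{trap}. Fix $r$ so small that the results of Section 7 apply and $\|S_p-S\|\le\delta/2$ on $\Omega$. By \eqref{family}, there is $\eta'\in(0,\eta]$ such that $\M(S_p)\le\ell-2\eta'$ on $\partial\Omega$.

If $s_v=\pm r$, then $S_p$ meets $B_\rho(v)$ in two disjoint arcs which realize the pairing with sign $\pm$. Their distance is bounded below, uniformly on this face of $\Omega$. Using a truncated distance function for $u$, we see that $S_p\in K_\pm(v,\theta)$ for all sufficiently small $\theta$. We fix such a $\theta$ with $2m\theta<\eta'$, and take the sets $K_\pm(v,\theta)$ in $\mathcal Z_{\delta_0}$. For any current $T$ of finite mass, let
\[P_v(T)=\dist(T,K_-(v,\theta))-\dist(T,K_+(v,\theta)),\]
where the distances refer to the norm $\|\cdot\|$. The map $P=(P_0,(P_v)_v)$ takes values in $\R^q\times\R^m$ and is Lipschitz continuous. By Proposition \ref{wall}(i), we have $\pm P_v>0$ on $K_\pm(v,\theta)$. Hence Proposition \ref{wall}(ii) implies
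\begin{equation}\label{barrier}
T\in\mathcal Z_{\delta_0},\quad P(T)=0\qquad\Longrightarrow\qquad\M(T)>\ell-\eta'.
\end{equation}

We apply Proposition \ref{test} with $\gamma\le\min\{\eta',\delta/2\}$. For small $\eps$, we obtain a family $U_p$ with $\E(U_p)\le\ell+\eta$ and $\|T(U_p)-S\|\le\delta$, such that $\E(U_p)\le\ell-\eta'$ on $\partial\Omega$. If $\gamma$ is small enough, then also
\begin{equation}\label{faces}
\langle P_0(T(U_p)),\xi\rangle>0\ \text{ for }|\xi|=r,\qquad s_v\,P_v(T(U_p))>0\ \text{ for }|s_v|=r.
\end{equation}

Suppose that no solution with the required properties exists for a sequence $\eps_k\to0$. Fix a large $k$, and let $U_p(t)$ be the flow line starting at $U_p$. Define
\[t(p)=\inf\{t\ge0:\E(U_p(t))\le\ell-\eta'\}.\]
By Proposition \ref{trap}, we have $\|T(U_p(t))-S\|\le2\delta$ up to time $t(p)$. This time is finite, since otherwise Proposition \ref{basic}(ii) would produce a solution of the excluded kind. For the same reason, $\D>0$ at time $t(p)$. The energy is therefore strictly decreasing there, and $t(p)$ is continuous in $p$. Moreover, $t(p)=0$ on $\partial\Omega$.

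By \eqref{faces}, the continuous map $p\mapsto P\big(T(U_p(t(p)))\big)$ is linearly homotopic to the identity through maps without zeros on $\partial\Omega$. Hence it has a zero in $\Omega$. We have thus found pairs $U_k$ with
\[P(T(U_k))=0,\qquad\E(U_k)\le\ell-\eta',\qquad\|T(U_k)-S\|\le2\delta.\]
By Theorem \ref{pps}(i), a subsequence of $T(U_k)$ converges to a cycle $T\in\mathcal Z_{\delta_0}$ with $P(T)=0$ and $\M(T)\le\ell-\eta'$. This contradicts \eqref{barrier}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Letting $\delta$ tend to zero sufficiently slowly as $\eps\to0$, we obtain from Proposition \ref{exist} solutions $U_\eps$ with $T(U_\eps)\to S$ and $\limsup\E(U_\eps)\le\ell$. By Theorem \ref{pps}(i), every limit of the measures $\mu(U_\eps)$ dominates $\mathcal H^1|_S$. Its mass is at most $\ell$, so it equals $\mathcal H^1|_S$.
\end{proof}

\section{Generic metrics}

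B.~Staffa \cite{St} proved that, for a residual set of smooth metrics, every connected embedded geodesic net is nondegenerate. Since nondegeneracy can be checked on each component, the same holds for all geodesic nets in our sense. It remains to deal with crossings.

\begin{proposition}\label{nocross}
For a residual set of smooth metrics, no nondegenerate geodesic net whose vertices have valence four has a crossing.
\end{proposition}

\begin{proof}
There are countably many abstract graphs of valence four, so we may fix one. Let $f_0$ be a constant speed parametrization of a nondegenerate net of this type for a metric $g_0$. The proof of Proposition \ref{hessian}(i) does not involve the orientation. By the implicit function theorem, $(g_0,f_0)$ has a neighborhood $\mathcal V\times\mathcal W$ such that each metric $g\in\mathcal V$ has exactly one parametrized net $f(g)\in\mathcal W$, and $f(g)$ depends continuously on $g$. Countably many such neighborhoods cover all nondegenerate pairs. The set of $g\in\mathcal V$ for which $f(g)$ has a crossing is closed in $\mathcal V$. It suffices to show that it has empty interior.

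Suppose that $f(g)$ has a crossing with directions $\pm a,\pm b$, and let $n$ be a unit vector orthogonal to $a$ and $b$. The four unit vectors
\[\pm a\cos t+n\sin t,\qquad\pm b\cos t-n\sin t\]
add up to zero, and no two of them are opposite for small $t\ne0$. At every crossing, we replace the edges by curves which start as geodesics in these directions and rejoin the old edges after a fixed short distance. This can be done so that the new graph converges smoothly to $f(g)$ as $t\to0$. Its curvature vector $k_t$ is supported away from the vertices, and tends to zero smoothly. Choose functions $h_t\to0$ which vanish on the new graph and near its vertices, and which satisfy $\nabla h_t=k_t$ along the edges. Then the new graph is a geodesic net for the metric $e^{2h_t}g$. It must coincide with $f(e^{2h_t}g)$, and it has no crossing.
\end{proof}

\begin{proof}[Proof of Theorem \ref{generic}]
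Let $S$ be a Ginzburg-Landau limit. Applying Proposition \ref{slow} to constant flow lines, we obtain a cycle which is supported in $S$ and has multiplicity $\pm1$ on every edge. Hence every vertex has even valence.

Conversely, let the metric belong to the residual sets of \cite{St} and Proposition \ref{nocross}. Let $S$ be a net all of whose vertices have valence four. Then $S$ is nondegenerate and has no crossing. Any orientation with two incoming edges at each vertex is therefore admissible, and Theorem \ref{main} applies.
\end{proof}

We conclude by noting that the hypotheses of Theorem \ref{main} impose no restriction on the topology of the net. Take any embedded finite graph of valence four in $M$. After an isotopy, its edges are geodesic near the vertices and point in the directions of a regular tetrahedron. A conformal change as in Proposition \ref{nocross} makes it a geodesic net $S$. Next, multiply the metric by $1+t\chi\,\dist(\cdot,S)^2$, where $\chi\geq0$ is supported near $S$, vanishes near the vertices, and equals $1$ on $S$ outside small balls about them. This adds $t\int_S\chi\,|X^\perp|^2$ to $Q$. If the balls are small and $t$ is large, then $Q(X,X)\ge\int_S|X^\perp|^2$, so $S$ is nondegenerate. By the implicit function theorem, every nearby metric carries a net of the same type to which Theorem \ref{main} applies.

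\end{document}
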